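\documentclass[reqno,11pt]{amsart}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[parfill]{parskip}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\de}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Var}{Var}
\newcommand{\Trs}{\Tr_{\mathrm{sing}}}
\newcommand{\grot}{\gamma^{\mathrm{rot}}}

\title[Mass gap in Yang--Mills matrix quantum mechanics]{Mass gap and confinement in Yang--Mills quantum mechanics with many matrices}
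\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the spectral gap of bosonic $SU(N)$ Yang--Mills quantum mechanics stays open in the 't~Hooft limit when the number $D$ of matrices is large but fixed. We determine the gap to leading order in $D$ and show that the gauged model is confined at low temperature. For every $D\ge2$ we obtain a uniform gap for states orthogonal to the $O(D)$-invariant ones. The main tool is Gaussian domination on blocks of time, applied to one matrix at a time.
\end{abstract}

\maketitle

\section{Introduction}

The spectral gap of a Schr\"odinger operator is usually hard to bound uniformly in the number of variables. Uniformly convex potentials are an exception. By a theorem of Brascamp and Lieb \cite{BL76}, their ground states are log-concave perturbations of a Gaussian, and their gap is at least that of the corresponding harmonic oscillator.

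Here we study an operator that is far from this situation. Its variables are $D$ traceless Hermitian $N\times N$ matrices, and it is given by
\begin{equation}\label{eq:phys}
-\frac12\Delta-\frac{g^2}{4}\sum_{i,j=1}^D\Tr\,[X_i,X_j]^2 .
\end{equation}
This is the Yang--Mills Hamiltonian for spatially constant fields in $D$ space dimensions \cite{Lu83}. It is also the matrix regularization of the bosonic membrane \cite{Ho82}, and for $D=9$ it is the bosonic part of the BFSS model \cite{BFSS97}. There is no mass term, and $g$ can be scaled out. The potential vanishes on all commuting tuples, and the convex hull of these is the whole space. Nevertheless the spectrum is discrete for each $N$, as shown by Simon \cite{Si83} and L\"uscher \cite{Lu83}.

The basic question is whether the gap survives the 't~Hooft limit, in which $N\to\infty$ with $\lambda=g^2N$ fixed. The ground state energy is then of order $N^2$, while the gap is expected to be of order one. Agarwal \cite{Ag06} developed a perturbation theory around a dynamically generated mass. Hynek \cite{Hy15} bounded the ground state energy in the planar limit and found that the gap remains finite to second order in an expansion of this type. From a formal $1/D$ expansion, Mandal, Mahato and Morita \cite{MMM09} predicted the mass $(\lambda D)^{1/3}$ to leading order. They also predicted that the gauged model is confined, meaning that its thermal free energy is of order $1$ rather than $N^2$, below a temperature asymptotic to $(\lambda D)^{1/3}/\log D$. More recently, Lin and Zheng \cite{LZ25} obtained very precise bootstrap bounds on ground state observables, as well as upper bounds on the gap. They point out that the existence of the confined phase is unproven. To our knowledge, no lower bound on the gap that is uniform in $N$ was known for any $D$.

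We prove the existence of both the gap and the confined phase for all sufficiently large $D$. The gap is $(1+o(1))(\lambda D)^{1/3}$ as $N\to\infty$ and then $D\to\infty$ (Theorem \ref{thm:gap}), and confinement holds up to $1-o(1)$ times the predicted temperature (Theorem \ref{thm:conf}). For every $D\ge2$ we prove a uniform gap outside the $O(D)$-invariant sector (Theorem \ref{thm:rot}).

Our block decomposition comes from the work of Betz, Schmidt and Sellke \cite{BSS23} on self-attracting Brownian paths, which builds on Sellke's work on the polaron \cite{Se22}. They cut time into blocks, replace the interaction by a confining quadratic form on the good blocks, and control the remaining blocks by a weaker Gaussian bound. The interaction then needs to be strongly confining only on a typical set. Their argument requires a symmetric quasi-concave density, and ours has this property only in each matrix separately. We therefore let the other matrices supply the quadratic form. On a block where all matrices are bounded by $L$, their fluctuations generate a mass of order at least $L^{-3/4}$. Gaussian domination then improves the bound from $L$ to $CL^{3/4}$, and we iterate as in \cite{Se22}. For large $D$ we go on to show that the potential agrees with a uniformly convex function on the typical set, although this set is not convex. Local convexity has been used before for matrix integrals, on operator norm balls \cite{GS09}.

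Section 2 fixes the notation and states the results. Section 3 proves the two statements about path measures, and Section 4 deduces the statements about the spectrum. The appendices contain the estimates on Gaussian matrices that we need.

\section{Definitions and Results}

Let $N,D\ge2$. For matrices we write $\la A,A'\ra=\Tr A^*A'$ and $|A|^2=\la A,A\ra$, and $\|A\|$ is the operator norm. For tuples, $|X|^2=\sum_i|X_i|^2$. Let $\fh$ be the Euclidean space of traceless Hermitian $N\times N$ matrices. After a dilation, \eqref{eq:phys} becomes $(\lambda D)^{1/3}H$, where
\[
H=-\frac1{2N}\Delta+NV,\qquad V(X)=\frac1{4D}\sum_{i,j=1}^D|[X_i,X_j]|^2
\]
acts on $L^2(\fh^D)$. It commutes with simultaneous conjugation by $SU(N)$ and with the action of $O(D)$ on the index $i$. Conjugation invariant functions are called singlets, and $\Trs$ is the trace over the singlet subspace.

The ground state $\psi$ is simple and positive, so it is invariant under both groups. Let $E_0<E_1\le\dots$ be the eigenvalues of $H$ and put $\gamma_{N,D}=E_1-E_0$. Let $\grot_{N,D}\ge\gamma_{N,D}$ be the lowest eigenvalue of $H-E_0$ on the orthogonal complement of the $O(D)$-invariant functions.

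The letters $c,C$ denote positive absolute constants. The phrase ``$N$ large'' allows dependence on $D$ and on other fixed parameters, but not on the inverse temperature $\beta$. By $G,G_1,G_2,\dots$ we denote independent centred Gaussian elements of $\fh$ with covariance $N^{-1}\mathrm{Id}$. We use Gaussian domination in the following form, which follows from the Gaussian correlation inequality \cite{Ro14}.

\begin{prop}[{\cite[Proposition 2.4]{BSS23}}]\label{prop:dom}
Let $\nu_0$ be a centred Gaussian measure, and let $\nu$ be a probability measure such that $\de\nu/\de\nu_0$ is symmetric and quasi-concave. Let $f\ge0$ be symmetric. If $f$ is convex then $\nu(f)\le\nu_0(f)$. If $f$ is quasi-concave then $\nu(f)\ge\nu_0(f)$.
\end{prop}

We will always condition until $\nu$ is itself a centred Gaussian measure, with smaller covariance than $\nu_0$. In that case the conclusion goes back to Anderson \cite{An55} and also holds for degenerate $\nu$.

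We now introduce the path measures. Let $\beta\ge1$, and let $\mathcal W_{x,y}$ be the unnormalized Brownian bridge measure with generator $\Delta/2N$ on paths $[0,\beta]\to\fh^D$ from $x$ to $y$. Let $\varrho$ be either the point mass at the identity (the \emph{periodic} case) or Haar measure on $SU(N)$ (the \emph{gauged} case). Define the probability measure
\[
\bbP(\de U,\de X)=\frac1Z\,\e^{-N\int_0^\beta V(X(t))\de t}\,\varrho(\de U)\int_{\fh^D}\mathcal W_{x,UxU^*}(\de X)\,\de x .
\]
By the Feynman--Kac formula, $Z$ equals $\Tr\e^{-\beta H}$ or $\Trs\e^{-\beta H}$, respectively. Its finiteness follows from \eqref{eq:simon} below.

For $X\in\fh^D$ define operators on matrices by
\[
M(X)Y=\frac1D\sum_{j}[X_j,[X_j,Y]],\qquad M_i(X)Y=\frac1D\sum_{j\ne i}[X_j,[X_j,Y]].
\]
Let $\cF_i$ be generated by $U$ and the paths $X_j$, $j\neq i$. The potential is a quadratic form in $X_i$ plus a term not involving $X_i$. So given $\cF_i$, the path $X_i$ is centred Gaussian, and for continuous linear functionals $\ell$,
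\begin{equation}\label{eq:CM}
\Var(\ell(X_i)\mid\cF_i)=\sup_Y\frac{\ell(Y)^2}{N\cE_i(Y)},\qquad
\cE_i(Y)=\int_0^\beta\Big(|\dot Y|^2+\la Y,M_i(X(t))Y\ra\Big)\de t .
\end{equation}
The supremum is over nonzero $Y\in H^1([0,\beta];\fh)$ with $Y(\beta)=UY(0)U^*$. If we also condition on $X_i$ outside an open interval, the law is still Gaussian, though not centred. Its variances are given by \eqref{eq:CM} with $Y$ required to vanish outside that interval.

\begin{definition}
Divide $[0,\beta]$ into $\lfloor\beta\rfloor$ closed intervals of equal length, called \textbf{blocks}. A block $I$ is \textbf{$L$-bounded} if $\|X_j(t)\|\le L$ for all $j$ and all $t\in I$. It is \textbf{$m$-massive} if, for every $j$,
\begin{equation}\label{eq:mass}
\int_I\big(|\dot Y|^2+|[X_j,Y]|^2\big)\de t\ge m^2\int_I|Y|^2\de t\qquad\text{for all }Y\in H^1(I;\fh).
\end{equation}
A random set $\mathcal B$ of blocks is \textbf{$p$-sparse} if $\bbP(J\subseteq\mathcal B)\le p^{|J|}$ for every deterministic set $J$ of blocks.
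\end{definition}

Blocks have length in $[1,2)$. If \eqref{eq:mass} holds for all $j\ne i$, then averaging over these $j$ gives
\begin{equation}\label{eq:massE}
\int_I\big(|\dot Y|^2+\la Y,M_iY\ra\big)\de t\ge\frac{m^2}2\int_I|Y|^2\de t .
\end{equation}
Our first result says that a mass is generated on nearly all blocks.

\begin{theorem}\label{thm:blocks}
There are absolute constants $K\ge1$ and $m_*\in(0,1]$ with the following property. Call a block \textbf{good} if it is $K$-bounded and $m_*$-massive, and \textbf{bad} otherwise. For $D\ge2$, $N$ large and all $\beta\ge1$, the set of bad blocks is $\e^{-\sqrt N}$-sparse, in both the periodic and the gauged case.
\end{theorem}

The second result replaces $V$ by a uniformly convex potential.

\begin{theorem}\label{thm:convex}
For every $\mu\in(0,1)$ there are $D_0,\beta_0$ such that the following holds for each fixed $D\ge D_0$. For $N$ large there is a conjugation invariant function $\tilde V$ on $\fh^D$ such that $\tilde V(X)-\mu^2|X|^2/2$ is convex and Lipschitz, and such that $\tilde H=-\Delta/2N+N\tilde V$ satisfies
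\begin{align}
\Tr\e^{-\beta H}&=(1+O(N^{-k}))\Tr\e^{-\beta\tilde H},\label{eq:Z}\\
\Trs\e^{-\beta H}&\le(1+O(N^{-k}))\Trs\e^{-\beta\tilde H}\label{eq:Zs}
\end{align}
for every $k$, uniformly in $\beta\in[\beta_0,N]$.
\end{theorem}

These two theorems yield the main results. Energies are measured in units of $(\lambda D)^{1/3}$.

\begin{theorem}[Mass gap]\label{thm:gap}
For every $\eps>0$ there is $D_0$ such that for all $D\ge D_0$,
\[
\liminf_{N\to\infty}\gamma_{N,D}\ge1-\eps .
\]
In particular, $\inf_{N\ge2}\gamma_{N,D}>0$ for all sufficiently large $D$.
\end{theorem}

Since $\psi$ is a singlet, the same lower bound holds for the gap within the singlet subspace.

\begin{theorem}[Confinement]\label{thm:conf}
For every $\eps>0$ there is $D_0$ such that for all $D\ge D_0$ and $\beta\ge(1+\eps)\log D$,
\[
\limsup_{N\to\infty}\ \log\Trs\e^{-\beta(H-E_0)}\le1 .
\]
\end{theorem}

\begin{theorem}\label{thm:rot}
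There is an absolute constant $c>0$ such that $\liminf_{N\to\infty}\grot_{N,D}\ge c$ for every $D\ge2$.
\end{theorem}

The constant $1$ in Theorem \ref{thm:gap} is sharp. The matching upper bound is known at $N=\infty$, see \cite[(7) and (D1)]{LZ25}, and we include a short proof for finite $N$.

\begin{prop}\label{prop:upper}
For all $N,D\ge2$ we have $E_0\le\frac38D(N^2-1)$ and $\gamma_{N,D}\le\grot_{N,D}\le1$.
\end{prop}

\begin{proof}
Let $d=D(N^2-1)$. Take the trial state whose square is the density of $(G_i/\sqrt2)_{i\le D}$. Its kinetic energy is $d/4$. Since $\bbE|[G,Y]|^2=2|Y|^2$ for $Y\in\fh$, its potential energy is $(D-1)(N^2-1)/8$. Hence $E_0\le3d/8$.

Stationarity of the energy under dilations of $\psi$ gives $\|\nabla\psi\|_2^2/2N=2E_0/3\le d/4$. Each of the $d$ coordinate functions $f$ is odd under a reflection in $O(D)$, so
\[
\grot_{N,D}\|f\psi\|_2^2\le\la f\psi,(H-E_0)f\psi\ra=\frac1{2N}.
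\]
Now sum over $f$ and use the uncertainty principle $\int|X|^2\psi^2\ge d^2/(4\|\nabla\psi\|_2^2)\ge d/2N$.
\end{proof}

\begin{remark}
\normalfont
We have not computed $D_0$, and the proof would give a very large value. For $D=3$ or $D=9$ we obtain Theorem \ref{thm:rot}, but neither confinement nor a gap in the $O(D)$-invariant sector. We also do not prove deconfinement at higher temperatures.
\end{remark}

\section{Proofs of Theorem \ref{thm:blocks} and Theorem \ref{thm:convex}}

\subsection{Proof of Theorem \ref{thm:blocks}}

We first dominate a single matrix by Gaussian variables that are independent from block to block.

\begin{lemma}\label{lem:upper}
Fix $i$, $h\in[1/N,2]$ and $m>0$. Each of the following sets is $\e^{-N}$-sparse:
\begin{enumerate}
\item the blocks containing times $s,t$ with $|t-s|\le h$ and $\|X_i(t)-X_i(s)\|>C\sqrt h$;
\item the $m$-massive blocks $I$ for which the average $\bar X_{i,I}$ of $X_i$ over $I$ satisfies $\|\bar X_{i,I}\|>C/m$.
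\end{enumerate}
\end{lemma}

\begin{proof}
Fix a set $J$ of blocks and condition on $\cF_i$.

(1) Let $\omega_I(X_i)$ be the supremum of $\|X_i(t)-X_i(s)\|$ over $s,t\in I$ with $|t-s|\le h$. Since $\cE_i(Y)\ge\int|\dot Y|^2$, the increments of $X_i$ have smaller covariance than those of a Brownian motion $w$ in $\fh$ with generator $\Delta/2N$. Apply Proposition \ref{prop:dom} at finitely many times and pass to the limit by monotone convergence. With Lemma \ref{lem:standard} this gives
\[
\bbE\exp\Big(Nh^{-1/2}\sum_{I\in J}\omega_I(X_i)\Big)\le\prod_{I\in J}\bbE\exp\big(Nh^{-1/2}\omega_I(w)\big)\le\e^{CN|J|}.
\]
The claim follows from Markov's inequality.

(2) The event that \eqref{eq:mass} holds for all $j\ne i$ and $I\in J$ belongs to $\cF_i$. On this event, \eqref{eq:CM} and \eqref{eq:massE} show that $(\bar X_{i,I})_{I\in J}$ has conditional covariance at most $2/(m^2N)$. Hence
\[
\bbE\Big[\exp\Big(\frac{Nm}{\sqrt2}\sum_{I\in J}\|\bar X_{i,I}\|\Big)\Bigm|\cF_i\Big]\le\big(\bbE\,\e^{N\|G\|}\big)^{|J|}\le\e^{CN|J|},
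\]
and we conclude in the same way.
\end{proof}

The iteration starts from a crude bound, based on the zero-point energy argument of \cite{Si83}. Put $W(X)=N\sum_i|X_i|/(8\sqrt D)$.

\begin{lemma}\label{lem:crude}
For $N$ large, the blocks with $\int_IW(X(t))\,\de t>3N^3$ form an $\e^{-N}$-sparse set.
\end{lemma}

\begin{proof}
Fix $X_i$, with eigenvalues $x_a$, and read indices modulo $D$. In the variable $X_{i+1}$, the harmonic oscillator bound gives
\[
-\frac1{4N}\Delta_{i+1}+\frac N{4D}|[X_i,X_{i+1}]|^2\ge\frac1{4\sqrt D}\sum_{a,b}|x_a-x_b|\ge\frac{N|X_i|}{4\sqrt D}.
\]
The last step uses $\sum_bx_b=0$. Summing over $i$ yields
\begin{equation}\label{eq:simon}
H-W\ge H':=-\frac1{4N}\Delta+W\ge0 .
\end{equation}
By the Golden--Thompson inequality, $\Tr\e^{-H'}\le(N/\pi)^{D(N^2-1)/2}\int\e^{-W}\le\e^{N^3}$ for $N$ large. With $b=\lfloor\beta\rfloor$ it follows that $(\Tr\e^{-\beta H'})^{1/b}\le\e^{N^3}$. Also $Z^{-1/b}\le\e^{2E_0}\le\e^{N^3}$ by Proposition \ref{prop:upper}.

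The quantity $Z\,\bbE\exp(\sum_{I\in J}\int_IW)$ is the trace of a product of $b$ operators, on the full or on the singlet space. Of these, $|J|$ equal $\e^{-\beta(H-W)/b}$ and the rest equal $\e^{-\beta H/b}$. (To justify this, truncate $W$ and use monotone convergence at the end.) H\"older's inequality for Schatten norms gives
\[
\bbE\exp\Big(\sum_{I\in J}\int_IW\Big)\le\big(Z^{-1}\Tr\e^{-\beta H'}\big)^{|J|/b}\le\e^{2N^3|J|}.
\]
Markov's inequality finishes the proof.
\end{proof}

Next we show that bounded blocks are usually massive.

\begin{lemma}\label{lem:lower}
Let $N$ be large, let $L\le2N^3$ be a positive integer, and fix $j$. The $L$-bounded blocks on which \eqref{eq:mass} fails for $X_j$ with $m=m(L):=cL^{-3/4}$ form an $\e^{-N/2}$-sparse set.
\end{lemma}

\begin{proof}
Fix a block $I$. Condition on $\cF_j$ and on $X_j$ outside the interior of $I$, and suppose that $\|X_i\|\le L$ on $I$ for all $i\neq j$. Divide $I$ into $2L$ equal intervals. Let $I'$ be one of them, of length $h\in[1/2L,1/L]$. Divide $I'$ into $n=126$ equal pieces, and let $A_k$ be the average of $X_j$ over the $k$-th piece.

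Let $e_k$ be the tent function supported on the $k$-th piece with average one there. Since $M_j\le4L^2$ on $I$, we have for $Y_1,\dots,Y_n\in\fh$
\[
\cE_j\Big(\sum_ke_kY_k\Big)\le C(h^{-1}+L^2h)\sum_k|Y_k|^2\le CL\sum_k|Y_k|^2 .
\]
By \eqref{eq:CM}, the Gaussian vector $(A_k)_{k\le n}$ has conditional covariance at least $\sigma^2/N$ with $\sigma^2=c/L$. We apply Lemma \ref{lem:expander}. Outside an event of conditional probability $\e^{-N}$, either $\|X_j\|>L$ somewhere in $I'$, or
\[
\sum_k|[A_k,Y_0]|^2\ge\kappa|Y_0|^2\quad\text{for all }Y_0\in\fh,\qquad\kappa=cL^{-3/2}.
\]
Assume the latter, and that $\|X_j\|\le L$ on $I'$. Let $Y\in H^1(I';\fh)$ have average $\bar Y$, so that $\int_{I'}|Y-\bar Y|^2\le h^2\int_{I'}|\dot Y|^2$. Jensen's inequality and $hL\le1$ give
\[
\kappa h|\bar Y|^2\le n\int_{I'}|[X_j,\bar Y]|^2\le n\int_{I'}\big(2|[X_j,Y]|^2+8L^2|Y-\bar Y|^2\big)\le8n\int_{I'}\big(|[X_j,Y]|^2+|\dot Y|^2\big).
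\]
Since $\int_{I'}|Y|^2=h|\bar Y|^2+\int_{I'}|Y-\bar Y|^2$, this proves \eqref{eq:mass} on $I'$ with $m^{-2}=1+8n/\kappa$.

Sum over the intervals $I'$. The conditional probability that $I$ belongs to the set in the lemma is at most $2L\e^{-N}\le\e^{-N/2}$. The conditioning determines which of the other blocks belong to this set, so these bounds multiply.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:blocks}]
Let $L_0\in[N^3,2N^3]$ be a power of two. Discard the blocks in Lemma \ref{lem:crude}, and those in Lemma \ref{lem:upper}(1) with $h=2$. For each power of two $L\le L_0$, discard also the blocks in Lemma \ref{lem:lower}, and those in Lemma \ref{lem:upper}(2) with $m=m(L)$. Do this for each of the $D$ matrices.

A remaining block contains a time at which $\sum_i|X_i|\le24\sqrt DN^2$, and each $X_i$ oscillates on it by at most $C$. So it is $L_0$-bounded. If it is $L$-bounded for a power of two $L\le L_0$, then it is $m(L)$-massive, and therefore $CL^{3/4}$-bounded. Let $K$ be a power of two such that $CL^{3/4}\le L/2$ for all $L>K$. By induction the block is $K$-bounded, and then it is $m_*$-massive with $m_*=\min(m(K),1)$.

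We have discarded $R\le CD\log N$ sets, each of which is $\e^{-N/2}$-sparse. If their union contains $J\ne\emptyset$, then one of them contains at least $|J|/R$ blocks of $J$. For $N$ large this has probability at most $R\,2^{|J|}\e^{-N|J|/2R}\le\e^{-\sqrt N|J|}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:convex}}

For $X\in\fh^D$ let $B(X)$ be the $DN\times DN$ matrix whose $(j,i)$ block is $X_iX_j$. Note the order of the indices. Let $B^\circ(X)$ be the same matrix with the diagonal blocks set to zero. For any tuples $A,A'$, with or without the diagonal blocks,
\begin{equation}\label{eq:block}
\big\|(A_iA'_j)_{j,i}\big\|^2\le\sum_i\|A_i\|^2\sum_j\|A_j'\|^2 .
\end{equation}
The typical set is
\[
\cG(R,\eps)=\Big\{X\in\fh^D:\ \max_i\|X_i\|\le R,\quad1-\eps\le M(X)\le1+\eps\text{ on }\fh,\quad\|B(X)\|\le\eps D\Big\}.
\]
It is compact and conjugation invariant. We first show that the path stays in such a set, and then that $V$ lies above its tangent paraboloids there.

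For fixed $D$, we say that an event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(N^{-k})$ for every $k$, uniformly in $\beta\in[\beta_0,N]$ and in any time or rank parameter. By Theorem \ref{thm:blocks} and Lemma \ref{lem:upper}(1), w.o.p.
\begin{equation}\label{eq:allgood}
\text{all blocks are good, and }\max_i\|X_i(t)-X_i(t')\|\le CN^{-1/2}\text{ for }|t-t'|\le1/N .
\end{equation}
On this event, $M(X(t))$ and $B(X(t))$ change by $o(1)$ in norm over a time $1/N$. So a bound on either of them that holds w.o.p.\ at each fixed time also holds w.o.p.\ at all times, up to $o(1)$.

For $s\ge1$ let $(\mathrm C_s)$ be the following statement: for each $i$ there is an event in $\cF_i$, holding w.o.p., on which
\[
\frac1{2sN}\le\operatorname{Cov}(X_i(t)\mid\cF_i)\le\frac s{2N}\qquad\text{for all }t .
\]
This allows us to compare the whole tuple with independent matrices.

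\begin{lemma}\label{lem:replace}
Assume $(\mathrm C_s)$, fix $t$, and let $\Phi:\fh^D\to(0,\infty)$.
\begin{enumerate}
\item If $\Phi$ is symmetric and convex in each matrix separately, put $v=s/2$.
\item If $\Phi$ is a finite sum of positive functions that are symmetric and quasi-concave in each matrix separately, put $v=1/(2s)$.
\end{enumerate}
In both cases, $\Phi(X(t))\le\e^N\,\bbE\Phi(\sqrt vG_1,\dots,\sqrt vG_D)$ w.o.p., uniformly in $\Phi$.
\end{lemma}

\begin{proof}
Let $\Phi_i$ be the average of $\Phi(X_1(t),\dots,X_i(t),\sqrt vG_{i+1},\dots,\sqrt vG_D)$ over the matrices $G_j$. Then $\Phi_{i-1}$ is $\cF_i$-measurable. On the event in $(\mathrm C_s)$, Proposition \ref{prop:dom} and Fubini's theorem give $\bbE[\Phi_i\mid\cF_i]\le\Phi_{i-1}$. So on that event, $\Phi_i\le\e^{N/D}\Phi_{i-1}$ except with conditional probability $\e^{-N/D}$. Multiply these $D$ inequalities.
\end{proof}

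The last step of the next proof passes from flat test matrices to general ones by a level set decomposition, in the spirit of \cite{BiLi06}.

\begin{lemma}\label{lem:LLN}
Let $s_0\ge1$ and $\eta>0$, and let $D$ be large in terms of $s_0$ and $\eta$. If $(\mathrm C_s)$ holds for some $s\le s_0$, then w.o.p.\ $s^{-1}-\eta\le M(X(t))\le s+\eta$ on $\fh$ for all $t$.
\end{lemma}

\begin{proof}
In this proof constants may depend on $s_0$. It suffices to treat a fixed $t$. For Hermitian $Y$ let $Y^\circ=Y-(\Tr Y/N)\mathbf 1$, and define symmetric operators on the Hermitian matrices by
\[
\Theta_\pm Y=\pm\big(M(X(t))Y-s^{\pm1}Y^\circ\big).
\]
On the event \eqref{eq:allgood} we have $|\Theta_\pm Y|\le C|Y|$ and $\|\Theta_\pm Y\|\le C\|Y\|$. We will show that $\Theta_\pm\le\eta/2$.

Let $Y$ be Hermitian with $\|Y\|\le1$, rank at most $r$ and eigenvalues $y_a$. Then $N|[G,Y]|^2$ is distributed as $\sum_{a\ne b}(y_a-y_b)^2\xi_{ab}^2$ with independent standard normal $\xi_{ab}$. The weights are at most $4$ and sum to $2N|Y^\circ|^2\le2Nr$. Hence, for $u=D^{-1/2}\le1/16$,
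\[
\bbE\exp\big(\pm uN(|[G,Y]|^2-2|Y^\circ|^2)\big)\le\e^{16u^2Nr}.
\]
The set of such $Y$ has a $u$-net $\mathcal N$ in operator norm with at most $(C/u)^{4rN}$ elements, see Appendix \ref{app:gauss}. Apply the two cases of Lemma \ref{lem:replace} to
\[
\Phi_\pm(X)=\sum_{Y\in\mathcal N}\exp\Big(\pm uN\sum_j\big(2s^{\mp1}|[X_j,Y]|^2-2|Y^\circ|^2\big)\Big).
\]
We obtain that w.o.p., for all $Y\in\mathcal N$,
\[
2s^{\mp1}uND\,\la Y,\Theta_\pm Y\ra\le N+4rN\log(C/u)+16u^2DNr .
\]
Passing from the net to the whole set changes $\la Y,\Theta_\pm Y\ra$ by at most $Cur$. After a union bound over $r$, we have w.o.p.
\begin{equation}\label{eq:flat}
\la Y,\Theta_\pm Y\ra\le\zeta\,\|Y\|^2\rank Y\quad\text{for all Hermitian }Y,\qquad\zeta=CD^{-1/2}\log D .
\end{equation}

Now let $Y$ be Hermitian with $\|Y\|=1$, and let $p\ge2$ be an integer. For $k\ge0$, let layer $k$ consist of the eigenvalues with modulus in $(p^{-k-1},p^{-k}]$. The layers in some residue class modulo $p$ contribute at most $|Y|^2/p$ to $|Y|^2$. Setting these eigenvalues to zero changes $\la Y,\Theta_\pm Y\ra$ by at most $Cp^{-1/2}|Y|^2$.

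Write the rest as $Y_1+Y_2+\cdots$, where each $Y_l$ is a maximal run of retained layers, in order of decreasing modulus. Then $\|Y_l\|^2\rank Y_l\le p^{2p}|Y_l|^2$. The norm of $Y_{>l}=\sum_{l'>l}Y_{l'}$ is at most $1/p$ times the modulus of any nonzero eigenvalue of $Y_l$. Writing $\|\cdot\|_1$ for the trace norm, we get
\[
|\la Y_l,\Theta_\pm Y_{>l}\ra|\le C\|Y_l\|_1\|Y_{>l}\|\le C|Y_l|^2/p .
\]
Together with \eqref{eq:flat}, this gives $\la Y,\Theta_\pm Y\ra\le(\zeta p^{2p}+Cp^{-1/2})|Y|^2$. Choose $p$ large and then $D$ large.
\end{proof}

\begin{prop}\label{prop:typical}
For every $\eps\in(0,1)$ there are $D_0,\beta_0$ such that for $D\ge D_0$, w.o.p.\ $X(t)\in\cG(K,\eps)$ for all $t$. This holds in both the periodic and the gauged case.
\end{prop}

\begin{proof}
Extend the paths $Y$ in \eqref{eq:CM} to $\bbR$ by $Y(t+\beta)=UY(t)U^*$. Minimizing separately on the intervals of length $\beta/2$ on either side of $t$ shows that, for $a>0$,
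\begin{equation}\label{eq:sob}
\int_0^\beta\big(|\dot Y|^2+a^2|Y|^2\big)\ge2a\tanh(a\beta/2)\,|Y(t)|^2 .
\end{equation}
Conversely, given $Y(t)$, the path proportional to $\sinh(a(\beta/2-|\cdot-t|))$ on $[t-\beta/2,t+\beta/2]$ is admissible. For this path the integral equals $2a\coth(a\beta/2)|Y(t)|^2$.

By \eqref{eq:allgood} and \eqref{eq:massE}, w.o.p.\ the form $\cE_i$ lies between two absolute multiples of $\int(|\dot Y|^2+|Y|^2)$. This is an event in $\cF_i$. So \eqref{eq:CM} gives $(\mathrm C_{s_0})$ for an absolute constant $s_0\ge4$.

Suppose that $(\mathrm C_s)$ holds with $s\le s_0$. On \eqref{eq:allgood} we have $0\le M-M_i\le4K^2/D$. For $\eta$ small and $D$ large, Lemma \ref{lem:LLN} therefore shows that w.o.p.
\[
a^2\le M_i(X(t))\le b^2\quad\text{for all }t,\qquad a^2=s^{-1}-2\eta,\quad b^2=s+\eta .
\]
This is again an event in $\cF_i$. By \eqref{eq:CM} and the first paragraph, $(\mathrm C_{s'})$ holds with
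\[
s'=\max\big\{a^{-1}\coth(a\beta_0/2),\ b\coth(b\beta_0/2)\big\}.
\]
Choose $\eta\le\eps/2$ so small and $\beta_0$ so large that $s'\le\sqrt s+\eps/8$ for all $s\in[1,s_0]$. Then $s'-1\le(s-1)/2+\eps/8$. After a number of steps depending only on $\eps$, we reach $s\le1+\eps/2$. Lemma \ref{lem:LLN} then gives the required bounds on $M$.

The matrix $B^\circ(X)$ is affine in each $X_i$, and changing the sign of $X_i$ conjugates it by a unitary. So Lemma \ref{lem:replace}(1) applies with $s=s_0$ to $\Phi=\exp\big(N\|B^\circ\|/(14s_0\sqrt D)\big)$. By Lemma \ref{lem:cross}, we get $\|B^\circ(X(t))\|\le28s_0\sqrt D$ w.o.p. The diagonal blocks have norm at most $K^2$. For $D$ large this gives the required bound on $B$.
\end{proof}

The next lemma is deterministic. It makes no claim about $V$ along the segment from $X$ to $X'$.

\begin{lemma}\label{lem:tangent}
Let $1/N\le\eps\le1$ and $X,X'\in\cG(K+1,\eps)$. Then
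\[
V(X')\ge V(X)+\la\nabla V(X),X'-X\ra+\tfrac12\big(1-C\eps^{1/20}\big)|X'-X|^2 .
\]
\end{lemma}

\begin{proof}
Put $Y=X'-X$, $S=\sum_iX_i^2$, $S'=\sum_iX_i'^2$ and $T=\sum_iY_i^2$. Then $\Tr T=|Y|^2$ and $\|T\|\le CD$.

\emph{Step 1: consequences of the bound on $M$.} On all complex matrices, $M=M(X)$ differs by at most $\eps$ from the orthogonal projection onto the traceless ones. For a unit vector $v$ and an orthonormal basis $(w_a)$ of $\mathbb C^N$, the identity $\Tr X_i=0$ gives
\[
\frac1N\sum_a\la vw_a^*,M(vw_a^*)\ra=\frac1D\Big(\la v,Sv\ra+\frac{\Tr S}N\Big).
\]
The left side is within $\eps+N^{-2}\le2\eps$ of $1$. Averaging over $v$ gives $|\Tr S/(ND)-1/2|\le\eps$, and hence
\begin{equation}\label{eq:S}
\|S/D-1/2\|\le3\eps .
\end{equation}
For an orthogonal projection $P$ of rank $r$ we have $\la P,MP\ra\ge r-r^2/N-\eps r$. Therefore
\begin{equation}\label{eq:small}
\sum_i|PX_iP|^2=\Tr PS-\frac D2\la P,MP\ra\le Dr\Big(4\eps+\frac rN\Big).
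\end{equation}
The same bounds hold for $X'$.

\emph{Step 2: two identities.} For tuples of matrices let $q(a,b,c,d)=\sum_{i,j}\Tr a_ib_jc_id_j$. This form is invariant under cyclic shifts of its arguments. Put $Q(X)=q(X,X,X,X)$, so that $2DV(X)=\Tr S^2-Q(X)$. The bound on $B$ gives
\begin{equation}\label{eq:q}
|q(X,X,c,d)|\le\eps D|c||d|,\qquad|q(X',X',c,d)|\le\eps D|c||d| .
\end{equation}
We need a lower bound on $\Gamma=2D\big(V(X')-V(X)-\la\nabla V(X),Y\ra\big)$. Expanding $\Tr S'^2$ gives
\begin{equation}\label{eq:id1}
\Gamma=2\Tr ST+|S'-S|^2-\Gamma_Q,\qquad\Gamma_Q=Q(X')+3Q(X)-4q(X,X,X,X').
\end{equation}
Expanding in $Y$ gives
\begin{align*}
\Gamma_Q&=4q(X,X,Y,Y)+2q(X,Y,X,Y)+4q(X,Y,Y,Y)+Q(Y),\\
q(X',X',Y,Y)&=q(X,X,Y,Y)+2q(X,Y,Y,Y)+Q(Y).
\end{align*}
We eliminate $q(X,Y,Y,Y)$ and use $\sum_{i,j}|[X_i,Y_j]|^2=2\Tr ST-2q(X,Y,X,Y)$. The result is
\begin{equation}\label{eq:id2}
\Gamma=\sum_{i,j}|[X_i,Y_j]|^2+|S'-S|^2+Q(Y)-2q(X,X,Y,Y)-2q(X',X',Y,Y).
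\end{equation}

\emph{Step 3: the case $|Y|^2\ge\sqrt\eps DN$.} Since $|X|^2,|X'|^2\le CDN$, the bounds \eqref{eq:q} give $|\Gamma_Q|\le C\eps D^2N\le C\sqrt\eps D|Y|^2$. By \eqref{eq:id1} and \eqref{eq:S}, we get $\Gamma\ge(1-C\sqrt\eps)D|Y|^2$.

\emph{Step 4: the case $|Y|^2<\sqrt\eps DN$.} By \eqref{eq:id2}, \eqref{eq:q} and $M\ge1-\eps$,
\[
\Gamma\ge(1-5\eps)D|Y|^2-|Q(Y)| .
\]
Let $\tau=\eps^{1/5}D$, let $P$ be the spectral projection of $T$ for $[\tau,\infty)$, and let $P^\perp=1-P$. The rank of $P$ satisfies $r\le|Y|^2/\tau\le\eps^{3/10}N$. So \eqref{eq:small} for $X$ and $X'$ gives
\[
\sum_i|PY_iP|^2\le C\eps^{3/10}Dr\le C\eps^{1/10}|Y|^2 .
\]
By linearity and cyclicity,
\[
Q(Y)=q(Y,P^\perp Y,Y,Y)+q(PYP^\perp,Y,Y,Y)+q(Y,PYP,Y,Y).
\]
The Cauchy--Schwarz inequality gives
\[
|q(a,b,Y,Y)|^2\le\Tr T^2\sum_{i,j}|a_ib_j|^2\le CD|Y|^2\sum_{i,j}|a_ib_j|^2 .
\]
For the first two terms, the last sum is at most $\sum_{i,j}|Y_iP^\perp Y_j|^2=\Tr P^\perp T^2\le\tau|Y|^2$. For the third, it is at most $\|T\|\sum_j|PY_jP|^2\le C\eps^{1/10}D|Y|^2$. Hence $|Q(Y)|\le C\eps^{1/20}D|Y|^2$.
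\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
Choose $\eps<1/2$ with $1-C(2\eps)^{1/20}\ge\mu^2$, where $C$ is the constant in Lemma \ref{lem:tangent}. Put $\cG=\cG(K,\eps)$ and $\cG'=\cG(K+1,2\eps)$, and take $D_0,\beta_0$ from Proposition \ref{prop:typical}. In particular $\cG$ is nonempty for $N$ large.

If $X\in\cG$ and $|X'-X|\le1$, then $\|M(X')-M(X)\|\le CD^{-1/2}$. By \eqref{eq:block}, also $\|B(X')-B(X)\|\le C\sqrt D$. So after increasing $D_0$, the set $\cG'$ contains all points within distance one of $\cG$. Define
\[
\tilde V(X')=\max_{X\in\cG'}\Big\{V(X)+\la\nabla V(X),X'-X\ra+\frac{\mu^2}2|X'-X|^2\Big\}.
\]
This function is conjugation invariant, and $\tilde V=V$ on $\cG'$ by Lemma \ref{lem:tangent}. The function $\tilde V-\mu^2|\cdot|^2/2$ is a maximum of affine functions with bounded slopes, so it is convex and Lipschitz.

Paths that stay in $\cG'$ have the same weight for $V$ and for $\tilde V$. Thus \eqref{eq:Zs} follows from Proposition \ref{prop:typical} in the gauged case.

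For \eqref{eq:Z} we must show that the periodic path measure $\tilde\bbP$ of $\tilde V$ is concentrated on these paths too. It has a log-concave density with respect to the Gaussian measure on periodic paths with squared Cameron--Martin norm $N\int(|\dot Y|^2+\mu^2|Y|^2)$. Any such measure satisfies the Poincar\'e inequality $\Var(\chi)\le\tilde\bbE|\nabla\chi|^2$ for the Cameron--Martin gradient; see \cite{BL76}, and \cite{FU00} for infinite dimensions. Take
\[
\chi(X)=\Big(1-\max_t\operatorname{dist}(X(t),\cG)\Big)_+ .
\]
By \eqref{eq:sob}, $|\nabla\chi|\le1$ for $N$ large. The gradient vanishes almost surely on $\{\chi=0\}$ and on $\{\chi=1\}$. Hence
\[
\tilde\bbP(\chi=0)\,\tilde\bbP(\chi=1)\le\Var(\chi)\le\tilde\bbP(0<\chi<1).
\]
The measures $\bbP$ and $\tilde\bbP$ are proportional on $\{\chi>0\}$. By Proposition \ref{prop:typical},
\[
\tilde\bbP(\chi<1)\le2\,\frac{\tilde\bbP(0<\chi<1)}{\tilde\bbP(\chi=1)}=2\,\frac{\bbP(0<\chi<1)}{\bbP(\chi=1)}=O(N^{-k}).
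\]
Finally, $\bbP(\chi=1)\Tr\e^{-\beta H}=\tilde\bbP(\chi=1)\Tr\e^{-\beta\tilde H}$, which gives \eqref{eq:Z}.
\end{proof}

\section{Application to the Spectrum}

Let $\tilde H$ be as in Theorem \ref{thm:convex}, with ground state $\tilde\psi$ and ground state energy $\tilde E_0$. We compare it with a harmonic oscillator using the contraction principle of Milman \cite{Mi18}.

\begin{lemma}\label{lem:osc}
With $z=\e^{-\beta\mu}$,
\[
\Tr\e^{-\beta(\tilde H-\tilde E_0)}\le(1-z)^{-DN^2},\qquad\Trs\e^{-\beta(\tilde H-\tilde E_0)}\le\prod_{l\ge2}(1-z^l)^{-D^l}.
\]
\end{lemma}

\begin{proof}
Let $\nu_0$ be the Gaussian measure with density proportional to $\e^{-N\mu|X|^2}$, and let $\nu=\tilde\psi^2\,\de X$. By \cite[Theorem 6.1]{BL76}, $\de\nu/\de\nu_0$ is log-concave. Caffarelli's theorem \cite{Ca00} then says that the optimal transport map $F$ from $\nu_0$ to $\nu$ is $1$-Lipschitz. By uniqueness, $F$ commutes with conjugation.

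The map $f\mapsto f\circ F$ is an isometry from $L^2(\nu)$ into $L^2(\nu_0)$. It preserves singlets and does not increase the Dirichlet form $\frac1{2N}\int|\nabla f|^2$. By the min-max principle, the ordered eigenvalues of $\tilde H-\tilde E_0$ are at least the ordered excitation energies of the oscillator with frequency $\mu$. This holds on the full space and on the singlets.

The oscillator level $\mu l$ is isomorphic, as a representation, to the space of homogeneous polynomials of degree $l$. This gives the first bound. The invariant polynomials are generated by traces of words in $X_1,\dots,X_D$ \cite{Pr76}. There are $D^l$ words of length $l$, and those of length one have trace zero. This gives the second bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
We may assume $\eps\le1$. Apply Theorem \ref{thm:convex} with $\mu=1-\eps/4$. Fix $k>2/\mu$, and put $\beta=k\log N$ and $\delta=N^{2-k\mu}$. By \eqref{eq:Z} and Lemma \ref{lem:osc},
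\begin{equation}\label{eq:twobeta}
\Tr\e^{-\beta H}=(1+O(\delta))\,\e^{-\beta\tilde E_0},\qquad\Tr\e^{-2\beta H}=(1+O(\delta))\,\e^{-2\beta\tilde E_0}.
\end{equation}
So the probabilities $p_l=\e^{-\beta E_l}/\Tr\e^{-\beta H}$ satisfy
\[
1-O(\delta)=\sum_lp_l^2\le p_0\le\frac1{1+\e^{-\beta\gamma_{N,D}}} .
\]
Hence $N^{-k\gamma_{N,D}}=O(N^{2-k\mu})$, and $\liminf_N\gamma_{N,D}\ge\mu-2/k$. Let $k\to\infty$. The last assertion of the theorem follows because $\gamma_{N,D}>0$ for each $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conf}]
Keep $\eps\le1$ and $\mu=1-\eps/4$. In the preceding proof $p_0\to1$, so \eqref{eq:twobeta} also shows that $E_0-\tilde E_0\to0$ as $N\to\infty$.

Now fix $\beta\ge(1+\eps)\log D$. For $D$ large we have $\beta\ge\beta_0$ and $Dz\le D^{-\eps/2}\le1/2$. By \eqref{eq:Zs} and Lemma \ref{lem:osc},
\[
\limsup_{N\to\infty}\log\Trs\e^{-\beta(H-E_0)}\le-\sum_{l\ge2}D^l\log(1-z^l)\le2\sum_{l\ge2}(Dz)^l\le1 .\qedhere
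\]
\end{proof}

The last proof uses only Theorem \ref{thm:blocks}. In it we let $\beta\to\infty$ at fixed $N$, so bad blocks do occur.

\begin{proof}[Proof of Theorem \ref{thm:rot}]
Let $\mathsf r$ be the reflection $X_1\mapsto-X_1$. Its conjugates generate $O(D)$. So every eigenspace on which $O(D)$ acts nontrivially contains an $\mathsf r$-odd vector, and
\begin{equation}\label{eq:odd}
\frac{2\,\e^{-\beta(E_0+\grot_{N,D})}}{\Tr\e^{-\beta H}}\le1-\frac{\Tr\mathsf r\,\e^{-\beta H}}{\Tr\e^{-\beta H}} .
\end{equation}
Fix $N$ large, let $\beta$ be a large integer, and use the periodic measure. Given $X_2,\dots,X_D$, let $\cS(x,y)$ be the minimum of $\cE_1(u)$ over paths $u$ in $\fh$ from $x$ to $y$. Shifting the bridge by the minimizer shows that the integral over paths $X_1$ from $x$ to $y$ equals $\e^{-N\cS(x,y)/2}$ times a factor independent of $x$ and $y$. Therefore
\begin{equation}\label{eq:ratio}
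\frac{\Tr\mathsf r\,\e^{-\beta H}}{\Tr\e^{-\beta H}}=\bbE\left[\frac{\int_\fh\e^{-N\cS(x,-x)/2}\,\de x}{\int_\fh\e^{-N\cS(x,x)/2}\,\de x}\right].
\end{equation}
By Theorem \ref{thm:blocks}, at least half of the blocks are good, except with probability $2^\beta\e^{-\sqrt N\beta/2}\le\e^{-\beta}$. We claim that on this event
\begin{equation}\label{eq:flip}
\cS(x,-x)\le(1+C\e^{-c\beta})\,\cS(x,x)\qquad\text{for all }x\in\fh .
\end{equation}

Let $u$ be the minimizer for $\cS(x,x)$, so that $\ddot u=M_1u$, and put $p=\la u,\dot u\ra$. Then $\dot p=|\dot u|^2+\la u,M_1u\ra\ge0$ is the energy density. The function $|u|^2$ is convex and has equal values at $0$ and $\beta$. Thus $p(0)\le0\le p(\beta)$, while $p(\beta)-p(0)=\cS(x,x)$. On a good block $I$, the energy $e(I)=\int_I\dot p$ is at least $\int_I|\dot u|^2$. By \eqref{eq:massE} it is also at least $\frac12m_*^2\int_I|u|^2$. Hence $e(I)\ge\frac12m_*\int_I|p|$.

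Since $p$ is monotone, it takes both signs on at most one block. After reversing time if necessary, there are at least $\beta/4-1$ good blocks on which $p\ge0$. Across each of them, $p$ grows by a factor of at least $1+m_*/2$. The first of them, $I_0$, therefore has
\[
e(I_0)\le p(\max I_0)\le C\e^{-c\beta}\cS(x,x).
\]
Multiply $u$ by the function that equals $1$ before $I_0$, equals $-1$ after $I_0$, and is affine on $I_0$. The new path runs from $x$ to $-x$, and its energy exceeds that of $u$ by at most $Ce(I_0)$. This proves \eqref{eq:flip}.

When \eqref{eq:flip} holds, the ratio inside \eqref{eq:ratio} is at least $(1+C\e^{-c\beta})^{-N^2/2}$ by scaling. The ratio is always positive. So the right side of \eqref{eq:odd} is at most $CN^2\e^{-c\beta}+\e^{-\beta}$. Letting $\beta\to\infty$ gives $\grot_{N,D}\ge\min(c,1)$.
\end{proof}

\appendix

\section{Norms of Gaussian Matrices}\label{app:gauss}

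We use the following standard volume bounds for $\rho\in(0,1]$. The complex $N\times r$ contractions have a $\rho$-net in operator norm of size $(3/\rho)^{2rN}$. A projection of rank $r$ has the form $AA^*$, and a Hermitian contraction of rank at most $r$ has the form $AA'^*$, where $A,A'$ are such contractions. So any set of matrices of these two kinds has a $\rho$-net, consisting of its own elements, of size $(C/\rho)^{2rN}$ or $(C/\rho)^{4rN}$ respectively. For sets of pairs the bounds multiply.

\begin{lemma}\label{lem:standard}
We have $\bbE\,\e^{N\|G\|}\le\e^{CN}$. In the notation of the proof of Lemma \ref{lem:upper}, we also have $\bbE\exp(Nh^{-1/2}\omega_I(w))\le\e^{CN}$ for $h\in[1/N,2]$.
\end{lemma}

\begin{proof}
There is a set of at most $9^{2N}$ unit vectors $v$ such that $\|A\|\le2\max_v|\la v,Av\ra|$ for all Hermitian $A$. Each $\la v,Gv\ra$ is centred Gaussian with variance at most $1/N$, which gives the first bound.

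Each $w_v=\la v,wv\ra$ is a real Brownian motion with variance at most $1/N$ per unit time. With $t$ ranging over a grid of mesh $h$ in $I$,
\[
\omega_I(w)\le4\max_{v,t}\sup_{0\le s\le2h}|w_v(t+s)-w_v(t)| .
\]
The grid has at most $3N$ points. By the reflection principle, each pair $(v,t)$ contributes at most $4\e^{16N}$ to the expectation.
\end{proof}

\begin{lemma}\label{lem:cross}
For fixed $D$ and $N$ large, $\bbE\exp\big(N\|B^\circ(G_1,\dots,G_D)\|/(28\sqrt D)\big)\le\e^N$.
\end{lemma}

\begin{proof}
Haagerup and Thorbj\o rnsen \cite{HT05} proved that the norm of a polynomial with fixed matrix coefficients in independent GUE matrices converges almost surely to the norm of the same polynomial in a free semicircular system $(s_i)$. Removing the traces does not affect the limit.

Write $s_i=l_i+l_i^*$ with $l_i^*l_j=\delta_{ij}$, and let $e_{ji}$ be the $D\times D$ matrix units. Then $\sum_{i\ne j}e_{ji}\otimes s_is_j=a+a^*+b$, where
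\[
a=\sum_{i\ne j}e_{ji}\otimes l_il_j,\qquad b=\sum_{i\ne j}e_{ji}\otimes l_il_j^* .
\]
Here $a^*a=D-1$ and $b^*b=\sum_{i\ne j}e_{ii}\otimes l_jl_j^*\le1$. So the limiting norm is at most $2\sqrt D+1$.

For $N$ large, the set of $X\in\fh^D$ with $\max_i\|X_i\|\le3$ and $\|B^\circ(X)\|\le4\sqrt D$ therefore has Gaussian measure at least $1/2$. Let $\rho$ be the Euclidean distance from $(G_1,\dots,G_D)$ to this set. Gaussian concentration gives $\bbP(\rho>x)\le\e^{-Nx^2/2}$, and so $\bbE\,\e^{N\rho^2/4}\le2$. By \eqref{eq:block},
\[
\|B^\circ(G_1,\dots,G_D)\|\le4\sqrt D+6\sqrt D\rho+\rho^2\le7\sqrt D(1+\rho^2).
\]
The expectation in the lemma is thus at most $2\e^{N/4}$.
\end{proof}

\section{Commutators with Gaussian Matrices}

The following lemma says that a bounded number of Gaussian matrices form a quantum expander, whatever their means. The reduction to projections is a variant of Hastings' quantum Cheeger inequality \cite{Ha07}. We use two nested projections so that only a small power of $\sigma/L$ is lost.

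\begin{lemma}\label{lem:expander}
Let $n=126$ and $0<\sigma\le L$. Let $(A_1,\dots,A_n)$ be a Gaussian vector in $\fh^n$ with arbitrary mean and covariance at least $\sigma^2/N$. With probability at least $1-\e^{-N}$, either $\max_k\|A_k\|>L$ or
\[
\sum_k|[A_k,Y]|^2\ge c\,\sigma^2(\sigma/L)^{1/3}|Y|^2\qquad\text{for all }Y\in\fh .
\]
\end{lemma}

\begin{proof}
Call a pair of orthogonal projections $P\le R$ admissible if $r=\rank P\ge1$ and $\rank R\le\min(8r,N/2)$. Put $\phi(P,R)=\big(\sum_k|PA_k(1-R)|^2\big)^{1/2}$.

The quantity $\sqrt2\,\phi(P,R)$ is the length of the orthogonal projection of $(A_k)$ onto a subspace of $\fh^n$ of dimension $d=2nr(N-\rank R)\ge nrN$. This projection has density at most $(N/2\pi\sigma^2)^{d/2}$, and the unit ball of $\bbR^d$ has volume at most $(2\pi\e/d)^{d/2}$. So for $s\in(0,1)$,
\[
\bbP\big(\phi(P,R)\le s\sigma\sqrt r\big)\le(2\e s^2rN/d)^{d/2}\le s^{nrN}.
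\]
Suppose that $\max_k\|A_k\|\le L$. Moving $P$ and $R$ by at most $\rho$ in operator norm, with their ranks fixed, then changes $\phi$ by at most $3\sqrt{nr}\,\rho L$. Take $\rho=s\sigma/(6\sqrt nL)$. For given $r$, the $\rho$-nets of admissible pairs for all values of $\rank R$ contain at most $(CL/s\sigma)^{18rN}$ elements in total.

Choose $s=c(\sigma/L)^{1/6}$, with $c$ so small that $s^{126}(CL/s\sigma)^{18}\le1/10$. Outside an event of probability $\sum_{r\ge1}10^{-rN}\le\e^{-N}$, either $\max_k\|A_k\|>L$ or
\begin{equation}\label{eq:vertex}
\phi(P,R)^2\ge\tfrac14s^2\sigma^2\rank P\qquad\text{for all admissible pairs.}
\end{equation}

Assume \eqref{eq:vertex} and let $Y\in\fh$. Subtract a median eigenvalue from $Y$, and change the sign if necessary. We obtain a matrix $Y'$, with eigenvalues $y_a$, that has at most $N/2$ positive eigenvalues and satisfies $\sum_a(y_a)_+^2\ge|Y|^2/2$. For $l\in\mathbb Z$ let $P_l$ be the spectral projection of $Y'$ for $[2^l,\infty)$, and let $r_l$ be its rank. Then $|Y|^2/6\le\sum_l4^lr_l<\infty$.

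If $r_{l-1}>8r_l$, then $4^lr_l<\frac124^{l-1}r_{l-1}$. So the indices with $r_{l-1}\le8r_l$ carry at least half of this sum. For each such index with $r_l\ge1$, the pair $(P_l,P_{l-1})$ is admissible. Hence
\[
\frac{s^2\sigma^2}{48}|Y|^2\le\sum_l4^l\phi(P_l,P_{l-1})^2=\sum_{k,a,b}|(A_k)_{ab}|^2\sum_{l:\,2y_b<2^l\le y_a}4^l,
\]
where the entries are taken in an eigenbasis of $Y'$. Every $l$ in the inner sum satisfies $2^l\le2(y_a-y_b)$. So the inner sum is at most $\frac{16}3(y_a-y_b)^2$, and the right side is at most $\frac{16}3\sum_k|[A_k,Y]|^2$.
\end{proof}

\end{document}
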